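\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\sph}{\mathbb S^{n-1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathcal Q}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title[Eventual regularity without cut-off]{Eventual Regularity of Large Solutions of the Boltzmann Equation without Angular Cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Boltzmann equation, long-range interaction, large data, $H$-theorem, compensated integrability, De Giorgi iteration}

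\begin{abstract}
We study solutions of arbitrary size of the non cut-off Boltzmann equation on $\T^n\times\R^n$, for all $n\ge2$, $s\in(0,1)$ and $\gamma>-n$. We prove that a classical solution is bounded after a finite time, and converges to equilibrium, provided that one space-time moment of it stays bounded. The moment measures how much mass is very fast, or lies where the gas hardly overlaps with the Maxwellian. No pointwise bound and no bound on derivatives is assumed, and the initial datum enters only through its entropy. For $0\le\gamma+2s\le2$ this removes the assumption of uniform smoothness from the theorem of Desvillettes and Villani. When the gas is coupled to an arbitrarily weak heat bath with superlinear friction, the result is unconditional: every datum of finite entropy generates a global renormalized solution which is $C^\infty$ after a time that does not depend on the datum. The proofs use a De Giorgi iteration in which Serre's compensated integrability replaces velocity averaging, so that no upper bound on the collision frequency is needed.
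\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, main theorems, and historical remarks}

Boltzmann's $H$-theorem predicts that a confined dilute gas ends up close to a Maxwellian, whatever its initial state. For long-range forces, Gressman and Strain \cite{GS} and Alexandre, Morimoto, Ukai, Xu and Yang \cite{AMUXY} described the last stage of this process: small smooth perturbations of a Maxwellian give global classical solutions. For large data one has the renormalized solutions with defect measure of Alexandre and Villani \cite{AV}. It is natural to ask whether a large solution eventually becomes regular, as Leray's solutions of the Navier--Stokes equations do \cite{Leray}.

The difficulty is that the $H$-theorem measures the distance to equilibrium by the entropy, which is supercritical. A state of very small relative entropy can contain a tiny, very dense cloud. Inside the cloud, after a rescaling, one meets the full large-data problem again. In this paper we show that such clouds disappear in finite time as long as they are heated, even though their internal dynamics is not controlled.

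We consider the {\em Boltzmann equation}
\begin{equation}\label{B}
\partial_tF+v\cdot\nabla_xF=\Q(F,F)
\end{equation}
for a density $F(t,x,v)\ge0$, where $x\in\T^n=\R^n/\mathbb Z^n$, $v\in\R^n$ and $n\ge2$. The collision operator is
\[
\Q(G,F)(v)=\int_{\R^n}dv_*\int_{\sph}d\sigma\ B(v-v_*,\sigma)\,[G_*'F'-G_*F].
\]
Stars and primes denote evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]

\subsection*{The collision kernel}
Let $\theta$ be the angle between $\sigma$ and $v-v_*$. We use the class of kernels of \cite{GS}.
\begin{itemize}
\item The kernel is supported in $\theta\le\pi/2$ and has the form
\begin{equation}\label{ker1}
B=|v-v_*|^\gamma\,b(\cos\theta),\qquad \gamma>-n .
\end{equation}
\item For some $c_b>0$ and $s\in(0,1)$,
\begin{equation}\label{ker2}
c_b\,\theta^{-1-2s}\le \sin^{n-2}\theta\ b(\cos\theta)\le c_b^{-1}\theta^{-1-2s},\qquad 0<\theta\le\pi/2 .
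\end{equation}
\end{itemize}
For $n=3$ the potential $r^{-(p-1)}$ gives $\gamma=(p-5)/(p-1)$ and $s=1/(p-1)$, so every $p>2$ is included. We write
\[
\nu=\max\{\gamma+2s,0\},\qquad \ang v=\sqrt{1+|v|^2},\qquad \mu(v)=(2\pi)^{-n/2}e^{-|v|^2/2}.
\]
Solutions of \eqref{B} are normalized by
\begin{equation}\label{norm}
\int_{\T^n\times\R^n}(1,v,|v|^2)\,(F-\mu)\,dx\,dv=0,
\end{equation}
and the relative entropy is $H(F)=\int\big(F\log(F/\mu)-F+\mu\big)\,dx\,dv$.

Our hypothesis is expressed through the overlap of $F$ with the Maxwellian,
\[
m(t,x)=\int_{\R^n}\min\{F,\mu\}\,dv,\qquad\text{and the weight}\qquad W=\ang v+\frac1{m(t,x)} .
\]
For a solution on $[0,T)$ it reads
\begin{equation}\label{hyp}
\sup_{0\le t<T-1}\ \int_t^{t+1}dt'\int_{\T^n\times\R^n}dx\,dv\ F\,W^k\le M_k ,
\end{equation}
where $FW^k=0$ at points where $m=0$.

\begin{theorem}[The Boltzmann equation]\label{thm1}
Assume \eqref{ker1} and \eqref{ker2}. For every $q>n+\nu+4$ there is a number $k=k(q,n,\gamma,s)$ with the following property. Let $F$ be a classical solution of \eqref{B} on $[0,T)$, $T\le\infty$, which satisfies \eqref{norm}, \eqref{hyp} and $H(F(0))\le H_0$. Then
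\begin{equation}\label{bound}
F(t,x,v)\le C_q\ang v^{-q}\qquad\text{for }T_*\le t<T,
\end{equation}
and $H(F(t))\le\varpi(t)$ for a function $\varpi$ which tends to $0$ at infinity. Here $T_*$, $C_q$ and $\varpi$ depend only on $q$, $H_0$, $M_k$, $n$ and the kernel. If $H_0$ is small enough in terms of the other parameters, one can take $T_*=2$.

Suppose that \eqref{hyp} holds for every $k$, and let constants depend on all the $M_k$. Then $T_*$ can be chosen independently of $q$. If moreover $0\le\gamma+2s\le2$ and $\int F\,dv\ge\rho_0>0$, then all derivatives of $F$ are bounded and rapidly decaying in $v$, uniformly for $t\ge T_*+1$, and $F(t)-\mu=O(t^{-\infty})$ in every polynomially weighted Sobolev norm.
\end{theorem}

Condition \eqref{hyp} holds for all $k$ if the velocity moments of $F$ are bounded in $L^1_{x,v}$ and $F$ has a fixed positive lower bound on some ball of velocities. These are two of the three assumptions of Desvillettes and Villani \cite{DV}. The third, a uniform bound on all derivatives, now belongs to the conclusion.

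The hypothesis does not bound the density. For instance, it is satisfied for every $k$ by the concentrating profile $\mu+(T-t)^{-1}\Phi\big(x/(T-t),v\big)$, where $\Phi\ge0$ is bounded with compact support. So the theorem does not exclude a singularity at an early time. It says that under \eqref{hyp} the solution cannot become large after $T_*$. The bound \eqref{bound} includes the range $\gamma+2s<0$, for which the $L^\infty$ estimate is named in \cite{IS} as the main missing step, even under pointwise hydrodynamic bounds.

All hypotheses can be dropped if the gas exchanges heat with a medium at rest, however weakly. Consider
\begin{equation}\label{FPB}
\partial_tF+v\cdot\nabla_xF=\Q(F,F)+\kappa\LL F,\qquad \LL F=\nabla_v\cdot\big(\ang v^a(\nabla_vF+vF)\big).
\end{equation}

\begin{theorem}[Weak heat bath]\label{thm2}
Assume \eqref{ker1} and \eqref{ker2}, and let $\kappa>0$ and $a>\nu$. There is a time $T_*$, depending only on $\kappa$, $a$, $n$ and the kernel, with the following property. For every $F_0\ge0$ with unit mass and $H(F_0)<\infty$, equation \eqref{FPB} has a global renormalized solution with defect measure which is a classical solution for $t>T_*$. All its derivatives are bounded and rapidly decaying in $v$ for $t>T_*$, and $F(t)\to\mu$ in every polynomially weighted Sobolev norm. The bounds and the convergence are uniform in $F_0$.
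\end{theorem}

The collision operator in \eqref{FPB} is not truncated or mollified in any way. The value $a=1$, a quadratic drag, is admissible for all inverse power laws, and any $a>0$ is admissible for $2<p\le3$. To our knowledge this is the first regularity theorem for arbitrary data, in two or more space variables, for an equation containing the classical Boltzmann operator.

\subsection{Notions of solution}
A {\em classical solution} is nonnegative and smooth, and it decays rapidly in $v$ together with all its derivatives, locally uniformly in $t$.

Write $\TT=\partial_t+v\cdot\nabla_x$. Let $\beta\in C^2([0,\infty))$ be concave, nondecreasing and eventually constant, with $\beta(0)=0$. A classical solution of \eqref{FPB} satisfies, with equality,
\begin{equation}\label{ren}
\begin{split}
\TT\beta(F)\ge{}&\Q(F,\beta(F))+\kappa\LL\beta(F)\\
&+\big(F\beta'(F)-\beta(F)\big)\big(S*_vF+\kappa\nabla_v\cdot(\ang v^av)\big)\\
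&+\int dv_*\,d\sigma\ BF_*'\,\Gamma_\beta-\kappa\ang v^a\beta''(F)|\nabla_vF|^2 .
\end{split}
\end{equation}
Here $\Gamma_\beta=\beta(F)+\beta'(F)(F'-F)-\beta(F')\ge0$, and $S$ is the kernel of the cancellation lemma \eqref{cancel}. Following \cite{AV}, a {\em renormalized solution with defect measure} is a function $F\ge0$ with these properties: $F\ang v^\nu$ is integrable on bounded time intervals; $F(t)$ has unit mass and $H(F(t))\le H(F_0)$ for a.e.\ $t$; and for all such $\beta$, \eqref{ren} holds in the sense of distributions with initial value $\beta(F_0)$. The term $\Q(F,\beta(F))$ is defined by duality in \eqref{dual}. The last term is read as $\kappa\ang v^a|\nabla_v\tilde\beta(F)|^2$, where $\tilde\beta'=\sqrt{-\beta''}$.

\subsection{Historical discussion}
Renormalized solutions were introduced by DiPerna and Lions, first for the Boltzmann equation with an added velocity diffusion \cite{DL88} and then for the cut-off equation itself \cite{DL89}. Their convergence to Maxwellians along sequences of times follows from compactness \cite{Des,Lions}. This gives no regularity.

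Desvillettes and Villani \cite{DV} obtained the rate $O(t^{-\infty})$ under the three assumptions recalled above. For $0\le\gamma+2s\le2$, Imbert and Silvestre \cite{IS}, building on \cite{Sil,IMS1,IMS2}, derived those assumptions from pointwise upper bounds on the mass, energy and entropy densities and a lower bound on the mass density. Other conditional results and continuation criteria are in \cite{HST,FRW,GHS}, and \cite{HJKLP,Lee} study relaxation at low regularity. These works control the solution at all times, by assuming bounds which prevent concentration in $x$. Theorem \ref{thm1} allows concentration and controls the solution after a waiting time.

Unconditional regularity for large data is known in the spatially homogeneous case (see \cite{ISV} for very soft potentials) and for the Landau--Fermi--Dirac equation \cite{GH}, where the exclusion principle bounds $F$. Pointwise bounds for hard spheres in one space variable are proved in \cite{Zhu}. On the other hand, singularities do form for very hard potentials, for the Landau equation \cite{Bed} and for the cut-off Boltzmann equation \cite{JSWZZ}.

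Several ideas in the proof come from earlier work. De Giorgi iterations on truncated entropies were used for homogeneous equations by Golse, Gualdani, Imbert and Vasseur \cite{GGIV} and by Golse, Imbert and Silvestre \cite{GIS}. Truncation along polynomial barriers appears in \cite{AMSY,OS}. Compensated integrability is due to Serre \cite{Serre}, who also applied it to the moments of solutions of the Boltzmann equation. Serre and Silvestre \cite{SS} combined it with a De Giorgi iteration for the multi-dimensional Burgers equation. The new ingredients here are an entropy inequality for the part of $F$ above a barrier in which no term is quadratic in the density, and a gain of integrability which needs no bound on the collision frequency.

\subsection{What remains open}
We do not prove unconditional eventual regularity for \eqref{B}. Theorem \ref{thm1} is an a priori estimate for classical solutions under \eqref{hyp}, and Theorem \ref{thm2} needs $\kappa>0$. The times $T_*$ come in part from a compactness argument and are not explicit.

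There is a heuristic reason to expect that the entropy alone cannot determine $T_*$ when $\kappa=0$. A cold and opaque grain is shielded by its own vapor, as fuel pellets are in a plasma \cite{PT}, and it may last for a very long time. Inside such a grain $m$ is very small. The term $1/m$ in $W$ limits this shielding, and the heat bath prevents it.

\section{Notation, reformulation, the main estimates, and the strategy}

We write $X\lesssim X'$ for $X\le CX'$. Unless we say otherwise, $C$ may depend on $n$, the kernel, $q$, $\kappa$, $a$ and $M_k$. It never depends on the solution, on the levels $\lambda$, $\eps$, $\tau$ below, or on a truncation parameter. An integral with no indicated variables is taken over all variables except $t$, and $\int_I\!\int$ includes an integration over $t\in I$.

\subsection{Reformulation}\label{sec:ref}
We treat two cases together. In both of them $F$ is a classical solution, of unit mass, of
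\begin{equation}\label{gen}
\TT F=\alpha\,\Q(F,F)+\kappa\LL F,\qquad 0\le\alpha(t,x)\le1 .
\end{equation}

\smallskip\noindent{\bf Case I.} Here $\kappa=a=0$, $\alpha=1$, and $F$ is as in Theorem \ref{thm1}, with $k$ as in \eqref{kdef}.

\smallskip\noindent{\bf Case II.} Here $\kappa>0$, $a>\nu$, and \eqref{gen} is the following approximation of \eqref{FPB}, with index $j\in\mathbb N$. Let $\chi$ be smooth with $\ind_{[0,1]}\le\chi\le\ind_{[0,2]}$ on $[0,\infty)$. We take $\alpha=\chi(j^{-1}\int F\,dv)$ and replace $B$ by
\[
B_j=\chi\Big(\frac{|v-v_*|}j\Big)\,\chi\Big(\frac1{j|v-v_*|}\Big)\,\ind_{\theta\ge1/j}\,B .
\]

Fix $q>n+a+\nu+4$ and let $w=\ang v^{-q}$. Since $\LL w=(n+a-q)\ang v^aw+O(\ang v^{a-2}w)$,
\begin{equation}\label{Lw}
\LL w\le Cw .
\end{equation}

The problem of Case II has a global classical solution for smooth, rapidly decaying, nonnegative data, by standard arguments. Indeed, by \eqref{Lw} the linear flow is positive and bounded on finite time intervals for the norm $\|F/w\|_\infty$, for each such $q$. The kernel $B_j$ is bounded and $|v'-v|\le2j$ on its support. Hence the nonlinear term is locally Lipschitz for this norm, and the factor $\alpha$ makes it grow at most linearly. It involves no derivatives, so weighted energy estimates propagate smoothness.

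In both cases the $H$-theorem gives $H(F(t_2))+\int_{t_1}^{t_2}\mathcal P\,dt\le H(F(t_1))$, where
\[
\mathcal P=\int\alpha D(F)\,dx+\kappa\int\ang v^aF\Big|\nabla_v\log\frac F\mu\Big|^2,\qquad D(F)=-\int\Q(F,F)\log F\,dv .
\]
The entropy controls $\int F(\ang v^2+\log_+F)\lesssim1+H(F)$. In Case II the energy balance $\frac d{dt}\int F\ang v^2+\kappa\int F\ang v^{2+a}\le C$ therefore gives
\begin{equation}\label{mom}
\int_t^{t+2}\!\!\int F\ang v^{2+a}\lesssim1+H(F(t)).
\end{equation}

Fix $\lambda_0\ge1$ with $\lambda_0w\ge2\mu$. For $\lambda\ge\lambda_0$ we split $F$ into the {\em excess} and a bounded part:
\[
F=h+\ell,\qquad h=(F-\lambda w)_+,\qquad \ell=\min\{F,\lambda w\}.
\]
The excess is Lipschitz and compactly supported in $v$.

By a {\em truncated kernel} we mean $B_j$ or $B\ind_{\theta\ge1/j}$. For such a kernel the gain and loss terms can be separated, and this shows that $\ind_{f>0}\Q(F,f)\le\Q(F,f_+)$. Kato's inequality gives $\ind_{f>0}\LL f\le\LL f_+$. Taking $f=F-\lambda w$, we find that a solution of \eqref{gen} with a truncated kernel satisfies
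\begin{equation}\label{sub}
\TT h\le\alpha\Q(h,h)+\alpha\Q(\ell,h)+\kappa\LL h+\lambda\ind_{h>0}\big(\alpha\Q(F,w)+\kappa\LL w\big).
\end{equation}

\subsection{Main estimates}
Let $I=[t_1,t_2]$ have length at most $2$. We measure the excess on $I$ by
\[
Y=\int_I\!\int(h+w\ind_{h>0})\ang v^{2+\nu},\qquad Z=\int_I\!\int h\log_+h\,\ang v^\nu,\qquad \A(\lambda,I)=Y+Z .
\]
For $0<\eps\le1/4$ put $\mu_\eps=\eps e^{-|v|^2/2}$ and
\begin{gather*}
\psi=\log_+\frac h{\mu_\eps},\qquad u=(\sqrt h-\sqrt\eps)_+,\\
\E(t)=\int\big(h\psi-(h-\mu_\eps)_++h\ang v^2\big).
\end{gather*}
Then
\begin{equation}\label{Ebd}
\int h\ang v^2\le\E\lesssim\int h\big(|\log\eps|\ang v^2+\log_+h\big).
\end{equation}
The dissipation at the point $(t,x)$ is
\[
\D=\int dv\,dv_*\,d\sigma\ B\,\ell_*(u'-u)^2\ \text{ in Case I},\qquad \D=\int dv\ |\nabla_vu|^2\ \text{ in Case II}.
\]
Finally, let $\mathbf A(t,x)=\int h\,(1,v)\otimes(1,v)\,dv$. This is a positive semi-definite matrix of size $n+1$. We denote its row-wise divergence in $(t,x)$ by $\Div\mathbf A$, and the total mass of a measure by $\|\cdot\|_{\mathcal M}$.

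\begin{proposition}[Entropy inequality for the excess]\label{energy}
Let
\[
U=\lambda^2\big(\E(t_1)+|\log\eps|\,Y+Z\big).
\]
Then
\[
\sup_I\E+\int_I\!\int\D+\kappa\int_I\!\int h\ang v^{2+a}+\|\Div\mathbf A\|_{\mathcal M((t_1,t_2)\times\T^n)}\lesssim U .
\]
\end{proposition}

\begin{proposition}[Gain of integrability]\label{gain}
Let $\delta=s/(4(n+2))$. Let $N=6+|\gamma+2s+1|$ in Case I and $N=0$ in Case II. For every $\tau\ge4\eps$,
\[
\int_I\!\int W^{-N}h\,\ind_{h>\tau}\lesssim U\,(U/\tau)^{\delta}.
\]
\end{proposition}

\begin{proposition}[A small excess disappears]\label{DG}
Suppose in Case I that
\begin{equation}\label{kdef}
k\ge\max\{\,2(1+\delta^{-1})(N+2+\nu),\ 8q+2+\nu\,\}.
\end{equation}
There is a constant $C_1$ with the following property. If $\lambda\ge\lambda_0$ and $\A(\lambda,[t_0,t_0+2])\le(2\lambda)^{-C_1}$, then $F\le(\lambda+1)w$ for $t\in[t_0+1,t_0+2]$.
\end{proposition}

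\subsection{Overview of the proof}
The usual way to gain integrability in a kinetic equation is an averaging lemma. That requires a bound on $\Q(h,h)$, which is quadratic in the density and is not known to be integrable. We never estimate this term. We use only that it conserves mass, momentum and energy, and that it almost decreases $\E$. Every other term in \eqref{sub} has a bounded factor.

The gain comes from two facts. First, the dissipation $\D$ prevents the excess from being concentrated in velocity, so a dense excess has a large pressure. Second, Serre's inequality limits how long a large pressure can persist when the external forces are small. It uses only the balance of mass and momentum, in which $\Q(h,h)$ does not appear.

\subsection{Outline of the rest of the article}
Sections \ref{sec:up}, \ref{sec:coer} and \ref{sec:DG} prove Propositions \ref{energy}, \ref{gain} and \ref{DG}. Section \ref{sec:eq} shows that the excess does become small and proves the theorems. Appendix \ref{app:A} collects standard formulas for $\Q$. Appendix \ref{app:B} shows that bounded solutions are uniformly smooth in Case II.

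\section{Upper bounds for the collision terms}\label{sec:up}

In the first three lemmas the kernel is truncated and all functions depend only on $v$. The function $h\ge0$ is bounded with compact support. As in Appendix \ref{app:A}, we write $z=v-v_*$, $y=v'-v$ and $\omega=v_*'-v$.

\subsection{The barrier}

\begin{lemma}\label{lem:K}
There is an operator $\K f(v)=\int\K(v,\xi)f(\xi)\,d\xi$, with a nonnegative kernel, such that for all $f\ge0$ and $i\in\{0,2\}$,
\[
|\Q(f,w)|\le\K f,\qquad \K w\lesssim\ang v^\nu w,\qquad \int\ang v^i\K f\lesssim\int\ang v^{i+\nu}f .
\]
\end{lemma}

\begin{proof}
Use \eqref{Qcarl} and split at $|y|=1$. For $|y|\le1$ the kernel is even in $y$, and $|\nabla^2w|\lesssim w$. So the first inequality holds with
\[
\K f=Cw\,\big((|\cdot|^\gamma+|\cdot|^{\gamma+2s})*f\big)+\int dv_*\,d\sigma\ B\,\ind_{|y|>1}f_*'w' .
\]
The first term satisfies the other two bounds because $\gamma>-n$. For the second term, the pre-post collisional change of variables and \eqref{ang} give
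\[
\int B\ind_{|y|>1}f_*w\ang{v'}^i\lesssim\int|z|^{\gamma+2s}f_*\ang{v_*}^i\,w\ang v^i\lesssim\int\ang v^{i+\nu}f .
\]

It remains to bound the second term pointwise when $f=w$. Where $\ang{v'}\ge\ang v/2$ we have $w'\lesssim w$, and \eqref{carl} gives the bound $w\int|\omega|^{\gamma+2s}w(v+\omega)\,d\omega\lesssim\ang v^\nu w$. Where $\ang{v'}<\ang v/2$ we have $|\omega|\ge|y|\ge\ang v/2$. Conservation of energy gives $\ang{v_*'}\ge\ang v/2$, so that $\ang{v_*'}\gtrsim|\omega|$. By \eqref{carl} this region contributes at most a constant times
\[
\ang v^{-n-2s}\int dy\ w(v+y)\int_{\omega\perp y,\ |\omega|\ge\ang v/2}d\pi_\omega\ |\omega|^{\gamma+2s+1-q}\lesssim\ang v^{\gamma-q}.\qedhere
\]
\end{proof}

\subsection{Collisions of the excess with itself}
In the next lemma the left side is quadratic in $h$ and the right side is linear.

\begin{lemma}\label{lem:hh}
We have $\displaystyle\int\Q(h,h)\,\psi\le C\int h\ang v^\nu$.
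\end{lemma}

\begin{proof}
Write $M=\mu_\eps$, $g=\min\{h/M,1\}$ and $f=(h/M-1)_+$. Then $h=Mg(1+f)$ and $\psi=\log(1+f)$. Put $P=(1+f)(1+f_*)$. We use $P\log(P'/P)\le P'-P$, and then the pre-post change of variables together with $M'M_*'=MM_*$:
\begin{align*}
\int\Q(h,h)\psi&=\frac12\int BMM_*\,gg_*\,P\log\frac{P'}P\le\frac12\int BMM_*\,gg_*\,(P'-P)\\
&=\frac12\int BMM_*\,(f+f_*+ff_*)(g'g_*'-gg_*).
\end{align*}
We have $g\le1$ everywhere, and $g=1$ where $f>0$. So the term containing $ff_*$ is nonpositive. By symmetry the rest is at most
\[
\int dv\ Mf\int dv_*\,d\sigma\ BM_*(g_*'-g_*).
\]
Since $Mf\le h$, it suffices to bound the inner integral above by $C\ang v^\nu$. Write
\[
M_*(g_*'-g_*)=\big((Mg)_*'-(Mg)_*\big)+(M_*-M_*')g_*' .
\]
By \eqref{cancel} the first part contributes $S*(Mg)\lesssim\ang v^\nu$. Where $|y|>1$ we bound the second part by $M_*$ and use \eqref{ang}. Where $|y|\le1$ it contributes, by \eqref{carl},
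\[
\int d\omega\ g(v+\omega)\int_{y\perp\omega,\ |y|\le1}d\pi_y\ \mathsf b(\omega,y)\big(M(v+\omega+y)-M(v+\omega)\big).
\]
As $\mathsf b$ is even in $y$, this is at most $C\int|\omega|^{\gamma+2s}e^{-|v+\omega|^2/4}d\omega\lesssim\ang v^\nu$.
\end{proof}

\subsection{Collisions with the bounded part}

\begin{lemma}\label{lem:lh}
If $0\le\ell\le\lambda w$, then
\[
\int\Q(\ell,h)\psi+\int B\ell_*(u'-u)^2+\Big|\int\Q(\ell,h)\,(1,v,|v|^2)\Big|\le C\lambda\int h\ang v^{2+\nu}.
\]
\end{lemma}

\begin{proof}
Let $\phi=-\log\mu_\eps$ and $\Delta=\phi'-\phi=v_*\cdot y-|y|^2/2$. Then $\min\{\Delta^2,|\Delta|\}\lesssim\ang{v_*}^2|y|^2$. By \eqref{ang} and \eqref{cancel}, each of
\[
\Big|\int By\,d\sigma\Big|,\quad\Big|\int B\Delta\,d\sigma\Big|,\quad\int B\min\{\Delta^2,|\Delta|\}\,d\sigma,\quad|S(z)|
\]
is at most $C\ang{v_*}^2(|z|^\gamma+|z|^{\gamma+2})$. The integral of this bound against $\ell_*\,dv_*$ is at most $C\lambda\ang v^{2+\nu}$. Since $\int\Q(\ell,h)\varphi=\int B\ell_*h(\varphi'-\varphi)$, the estimate for the moments follows.

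For $r\ge0$ and $\phi\in\R$ define
\[
\zeta(r,\phi)=(r-e^{-\phi})_+,\qquad \eta(r,\phi)=r\log_+(re^\phi)-\zeta(r,\phi).
\]
One checks directly that
\begin{equation}\label{id}
h(\psi'-\psi)=\big[\eta(h,\phi')-\eta(h,\phi)\big]+\big[\zeta(h',\phi')-\zeta(h,\phi)\big]-\Gamma,
\end{equation}
where $\Gamma=\int_h^{h'}(1-h/r)\ind_{r>\mu_\eps'}\,dr$. Let $\bar h=\max\{h,\eps\}$. Because $\mu_\eps'\le\eps$,
\[
\Gamma\ge\int_{\bar h}^{\bar h'}\Big(1-\frac{\bar h}r\Big)dr\ge\Big(\sqrt{\bar h'}-\sqrt{\bar h}\Big)^2=(u'-u)^2 .
\]
Next, $\partial_\phi\eta=\zeta$, and both $\zeta$ and $\partial_\phi\zeta$ lie in $[0,r]$. So the first bracket in \eqref{id} is at most $\zeta(h,\phi)\Delta+h\min\{\Delta^2,|\Delta|\}$. By \eqref{cancel}, with the roles of $v$ and $v_*$ exchanged, the integral of the second bracket against $B\ell_*$ is $\int S(z)\ell_*\zeta(h,\phi)$. We integrate \eqref{id} against $B\ell_*$ and use the bounds of the first paragraph.
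\end{proof}

\subsection{Proof of Proposition \ref{energy}}
Suppose first that the kernel is truncated. By \eqref{sub}, \eqref{Lw} and Lemma \ref{lem:K},
\begin{equation}\label{heq}
\TT h=\alpha\Q(h,h)+\alpha\Q(\ell,h)+\kappa\LL h+G-\mathsf n,\qquad G=\lambda\K h+C\lambda^2\ang v^\nu w\ind_{h>0},
\end{equation}
where $\mathsf n$ is a nonnegative measure. We multiply by $\Psi=\psi+\ang v^2$ and integrate. This is legitimate because $\psi$ is supported in the open set $\{h>0\}$, where $h$ is smooth. The left side gives $\E'(t)$. Collisions of $h$ with itself conserve $\ang v^2$, and
\[
\int\psi\LL h=-\int\ang v^ah|\nabla_v\psi|^2,\qquad \int\ang v^2\LL h\le-\int h\ang v^{2+a}+C\int h .
\]
With Lemmas \ref{lem:hh} and \ref{lem:lh} we obtain
\begin{multline}\label{dE}
\E'+\int\alpha B\ell_*(u'-u)^2+\kappa\int\ang v^ah\big(|\nabla_v\psi|^2+\ang v^2\big)+\int\ang v^2\mathsf n\\
\le C\lambda\int h\ang v^{2+\nu}+\int G\Psi .
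\end{multline}
On $\{h>\eps\}$ we have $\nabla_v\psi=\nabla_vh/h+v$, so $|\nabla_vu|^2\le h|\nabla_v\psi|^2+h|v|^2$.

We claim that $\int_I\!\int G\Psi\lesssim\lambda^2(|\log\eps|Y+Z)$. We have $\Psi\lesssim|\log\eps|\ang v^2+\log_+h$. By Lemma \ref{lem:K} and the inequality $\log_+h\le h$, only the term $\K h\,\log_+h$ needs an argument. For it we use
\[
h(\xi)\log_+h(v)\le h(\xi)\log_+\frac{h(\xi)}{w(\xi)}+w(\xi)h(v).
\]
Integrating against $\K(v,\xi)$ and using Lemma \ref{lem:K} gives
\[
\int\K h\,\log_+h\lesssim\int\ang v^\nu h\,\big(\log_+h+q\log\ang v\big)+\int\ang v^\nu w\,h ,
\]
and the claim follows.

Integrating \eqref{dE} in time now bounds the first three terms in the proposition. It also gives $\int_I\!\int\ang v^2(\mathsf n+G)\lesssim U$. To estimate $\Div\mathbf A$, integrate \eqref{heq} against $(1,v)\,dv$. The term $\Q(h,h)$ disappears, and
\[
\Div\mathbf A=\int dv\ (1,v)\big(\alpha\Q(\ell,h)+\kappa\LL h+G-\mathsf n\big).
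\]
We have $|\int(1,v)\LL h\,dv|\lesssim\int h\ang v^{1+a}dv$. Together with Lemma \ref{lem:lh}, this shows that the total mass is at most $CU$.

In Case I the kernel is not truncated. We then treat the part $\mathcal R_j$ of $\Q(F,F)$ which comes from $\theta<1/j$ as a source, and add $|\mathcal R_j|$ to $G$. Since $F$ is classical, \eqref{Qcarl} and dominated convergence show that $\int_I\!\int|\mathcal R_j|\Psi\to0$. We let $j\to\infty$ and use monotone convergence for $\D$. \qed

\section{Coercivity and compensated integrability}\label{sec:coer}

Let $\rho(t,x)=\int h\,dv$ and let $L\ge1$. We estimate the excess separately where it is concentrated in velocity, $h>L\rho$, and where it is not.

\subsection{The concentrated part}

\begin{lemma}\label{lem:nash}
At every $(t,x)$,
\[
\int dv\ W^{-N}h\,\ind_{h>\max\{4\eps,L\rho\}}\lesssim L^{-2s/n}(\D+\rho).
\]
\end{lemma}

\begin{proof}
In Case II we have $u^2\ge h/4\ge L\rho/4$ on the domain of integration. The claim follows from the Gagliardo--Nirenberg inequality $\int u^{2+4/n}dv\lesssim\rho^{2/n}\D$.

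In Case I we use a cone of nondegeneracy, as in \cite{Sil}. By the pre-post change of variables and \eqref{carl},
\[
\D\gtrsim\int dv\,dy\ \frac{(u(v+y)-u(v))^2}{|y|^{n+2s}}\,J(v,y),
\]
where
\[
J(v,y)=\int_{\omega\perp y,\ |\omega|\ge|y|}d\pi_\omega\ |\omega|^{\gamma+2s+1}\ell(v+\omega).
\]
Fix $v$. The function $\ell_0=\min\{F,\mu\}\le\ell$ has mass at least $1/W$. Since $\ell_0\le\mu$ and $|v|\le W$, the function $\ell_0(v+\cdot)$ has mass at least $1/(2W)$ in a shell $c/W\le|\omega|\le CW$. For $e\in\sph$, let $J_0(e)$ be its integral over the part of this shell lying in $e^\perp$. Then $J_0\le1$. The identity $\int_{\sph}de\int_{e^\perp}f\,d\pi=|\mathbb S^{n-2}|\int f(\omega)|\omega|^{-1}d\omega$ gives $\int J_0\,de\gtrsim W^{-2}$. Hence $J_0\gtrsim W^{-2}$ on a set $\Omega\subset\sph$ with $|\Omega|\gtrsim W^{-2}$, and
\[
J(v,y)\gtrsim W^{-2-|\gamma+2s+1|}=W^{4-N}\qquad\text{if }y/|y|\in\Omega\text{ and }|y|\le c/W .
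\]

Now suppose that $h(v)>\max\{4\eps,L\rho\}$. The set of $y$ with $h(v+y)>h(v)/4$ has measure at most $4/L$. Outside this set, $u(v)-u(v+y)\ge\frac12\sqrt{h(v)}$. Choose $r=C(W^2/L)^{1/n}$, with $C$ so large that the cone $\{y/|y|\in\Omega,\ |y|\le r\}$ has measure at least $8/L$. If $r\le c/W$, the integral in $y$ is at least a constant times
\[
W^{4-N}r^{-n-2s}L^{-1}h(v)\gtrsim W^{-N}L^{2s/n}h(v).
\]
If $r>c/W$, then $L\lesssim W^{n+2}$, and so $W^{-N}L^{2s/n}h(v)\lesssim h(v)$. We conclude by integrating in $v$.
\end{proof}

\subsection{The spread-out part}
We use the following theorem of Serre \cite{Serre}. Let $\mathbf B$ be an integrable, compactly supported field of positive semi-definite symmetric matrices of size $n+1$ on $\R^{n+1}$, whose divergence is a finite measure. Then
\begin{equation}\label{serre}
\int_{\R^{n+1}}(\det\mathbf B)^{1/n}\le c_n\|\Div\mathbf B\|_{\mathcal M}^{1+1/n}.
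\end{equation}

\begin{lemma}\label{lem:serre}
For every $\tau>0$ we have $\displaystyle\int_I\!\int h\,\ind_{\tau<h\le L\rho}\lesssim U\,(L^3U/\tau)^{1/(n+2)}$.
\end{lemma}

\begin{proof}
Apply \eqref{serre} to $\mathbf B=\ind_I(t)\varphi(x)\mathbf A$, where $\varphi\in C_c^\infty(\R^n)$ is nonnegative and equals $1$ on a period cell. The cut-off in $x$ adds at most $CY$ to the mass of the divergence, and the cut-off in $t$ adds at most $C\sup_I\E$. So $\|\Div\mathbf B\|_{\mathcal M}\lesssim U$ by Proposition \ref{energy}.

Where $\rho>0$, let $\bar v$ and $\Sigma$ be the mean and the covariance matrix of the probability density $h/\rho$, and let $\Theta=(\det\Sigma)^{1/2}$. Then $\det\mathbf A=\rho^{n+1}\Theta^2$. Therefore
\begin{equation}\label{press}
\int_I\!\int\rho^{1+1/n}\Theta^{2/n}\lesssim U^{1+1/n}.
\end{equation}
The ellipsoid $|\Sigma^{-1/2}(v-\bar v)|\le r$ has volume $Cr^n\Theta$, and the mass of $h$ outside it is at most $n\rho/r^2$. Choosing $r=(L\Theta)^{-1/(n+2)}$ gives
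\[
\int h\,\ind_{h\le L\rho}\,dv\lesssim\rho\,(Lr^n\Theta+r^{-2})\lesssim\rho\,(L\Theta)^{2/(n+2)}.
\]
Only points with $\rho>\tau/L$ contribute to the integral in the lemma. By H\"older's inequality, that integral is at most a constant times
\[
\Big(\int_I\!\int\rho\Big)^{\frac2{n+2}}\Big(\int_I\!\int\rho\,(L\Theta)^{2/n}\Big(\frac{L\rho}\tau\Big)^{1/n}\Big)^{\frac n{n+2}}.
\]
Now use $\int_I\!\int\rho\le Y\le U$ and \eqref{press}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gain}]
If $\tau\le U$ or $U=0$, the claim follows from $Y\le U$. Otherwise add Lemmas \ref{lem:nash} and \ref{lem:serre} with $L=(\tau/U)^{1/4}$, and use Proposition \ref{energy}.
\end{proof}

\section{The De Giorgi iteration}\label{sec:DG}

\subsection{Restoring the weights}
There are exponents $\delta_1>0$ and $0<\delta_2\le2\delta_1$ such that
\begin{equation}\label{G1}
\int_I\!\int h\ang v^{2+\nu}\ind_{h>\tau}\lesssim U^{1+\delta_1}\tau^{-\delta_2}\qquad(\tau\ge4\eps).
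\end{equation}
This follows from Proposition \ref{gain} and H\"older's inequality. In Case I, let $\vartheta=\delta/(2+2\delta)$. By \eqref{kdef},
\[
h\ang v^{2+\nu}\le(hW^{-N})^{1-\vartheta}(FW^k)^\vartheta ,
\]
so \eqref{hyp} gives \eqref{G1} with $\delta_1=\delta/2$ and $\delta_2=\delta(1-\vartheta)$. In Case II we interpolate with the bound $\int_I\!\int h\ang v^{2+a}\lesssim U$, and get $\delta_1=\delta_2=\delta(a-\nu)/(2+a)$.

The same moments control large velocities. For $R\ge1$,
\begin{equation}\label{G2}
\int_I\!\int h\ang v^{2+\nu}\ind_{\ang v>R}\lesssim
\begin{cases}R^{-8q}&\text{in Case I},\\ UR^{\nu-a}&\text{in Case II}.\end{cases}
\end{equation}
Finally, $\log_+h=\int_1^\infty\ind_{h>\tau}\,d\tau/\tau$, so \eqref{G1} implies
\begin{equation}\label{G3}
Z\lesssim\int_1^\infty\min\{Y,\ U^{1+\delta_1}\tau^{-\delta_2}\}\,\frac{d\tau}\tau .
\end{equation}

\subsection{Proof of Proposition \ref{DG}}
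For $i\ge0$ let $t^i=t_0+1-2^{-i}$. Let $h_i$ be the excess at the level $\lambda+1-2^{-i}$, and put $\A_i=\A(\lambda+1-2^{-i},[t^i,t_0+2])$. Suppose that $0<\A_i\le1/2$, and set
\[
d=2^{-i-1},\qquad R=\A_i^{-1/(4q)},\qquad \tau=dR^{-q}=d\A_i^{1/4},\qquad \eps=\tau/4 .
\]
By \eqref{Ebd} there is a time $t_1\in[t^i,t^{i+1}]$ at which the functional $\E$ of $h_i$ is at most $Cd^{-1}|\log\eps|\A_i$. We apply the preceding estimates to $h_i$ on $I=[t_1,t_0+2]$. Then
\[
U\lesssim\lambda^2d^{-1}|\log\eps|\,\A_i .
\]
Since $h_{i+1}=(h_i-dw)_+$,
\[
h_{i+1}+w\ind_{h_{i+1}>0}\le2d^{-1}h_i\ind_{h_i>dw}\le2d^{-1}h_i\big(\ind_{h_i>\tau}+\ind_{\ang v>R}\big).
\]
We bound these two terms by \eqref{G1} and \eqref{G2}. The $Z$ part of $\A_{i+1}$ is at most $CU^{1+\delta_1}$ by \eqref{G3}. Up to logarithms, the powers of $\A_i$ that occur are
\[
1+\delta_1-\frac{\delta_2}4,\qquad 2\ \text{ (Case I)}\quad\text{or}\quad1+\frac{a-\nu}{4q}\ \text{ (Case II)},\qquad 1+\delta_1 .
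\]
All of them exceed $1$. Hence there are constants $C$ and $\delta_3>0$ such that
\[
\A_{i+1}\le(2^{i+1}\lambda)^C\A_i^{1+\delta_3}.
\]
If $\A_0\le(2\lambda)^{-C_1}$ with $C_1$ large, induction gives $\A_i\le2^{-Ci/\delta_3}\A_0$. It follows that $\A(\lambda+1,[t_0+1,t_0+2])=0$. \qed

\subsection{Consequences}
Take $\lambda=\lambda_0$ and $\eps=1/4$, and write $H_1=1+H(F(t_1))$. Then $\E(t_1)\lesssim H_1$ by \eqref{Ebd}. Since $h+w\ind_{h>0}\le2F$, we also have $Y\lesssim H_1$, by \eqref{hyp} or \eqref{mom}. Now \eqref{G3} gives $U\lesssim H_1\log(2+U)$. As $U$ is finite,
\begin{equation}\label{apriori}
U\lesssim H_1^2 .
\end{equation}

\begin{corollary}\label{cor:L1}
For every $H_0$ there is $\eta_0>0$ with the following property. If $H(F(t_0))\le H_0$ and $\int_{t_0}^{t_0+2}\!\int|F-\mu|\le\eta_0$, then $F\le(\lambda_0+1)w$ on $[t_0+1,t_0+2]$.
\end{corollary}

\begin{proof}
Take $I=[t_0,t_0+2]$. Where $h>0$ we have $F>2\mu$, so $h+w\le2F\le4(F-\mu)$. H\"older's inequality with \eqref{hyp} or \eqref{mom} shows that $Y$ is small when $\eta_0$ is small. By \eqref{G3} and \eqref{apriori}, $Z\le C(H_0)Y^{1/2}$. Proposition \ref{DG} applies.
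\end{proof}

\begin{corollary}\label{cor:q}
Let $0<q_0<q$. Suppose that $F\le C_0\ang v^{-q_0}$ on $I=[t_0,t_0+2]$, and that $\int_I\!\int F\ang v^i\le C_i$ for all $i\ge1$. Then $F\le C\ang v^{-q}$ on $[t_0+1,t_0+2]$, where $C$ depends also on $q_0$ and the $C_i$.
\end{corollary}

\begin{proof}
The excess at level $\lambda$ is bounded by $C_0$ and is supported where $\ang v^{q-q_0}\ge\lambda/C_0$. So $\A(\lambda,I)$ decays faster than any power of $\lambda$. Proposition \ref{DG} applies for large $\lambda$.
\end{proof}

\begin{corollary}\label{cor:univ}
In Case II, $H(F(1))\le C$ for every initial datum.
\end{corollary}

\begin{proof}
Let $I=[t_1,t_1+d]$ with $d\le1$, and let $\vartheta=2/(2+a)$. Proposition \ref{gain}, \eqref{apriori} and the unit mass give
\[
\int_I\!\int h\log_+h\lesssim\int_1^\infty\min\{1,\ U^{1+\delta}\tau^{-\delta}\}\,\frac{d\tau}\tau\lesssim\log(1+H_1).
\]
By \eqref{mom} and H\"older's inequality, $\int_I\!\int F\ang v^2\lesssim H_1^\vartheta$. Since $F\le h+\lambda_0$, we obtain $\int_I(1+H(F))\,dt\lesssim H_1^\vartheta$. The entropy is nonincreasing, so the numbers $x_i=1+H(F(2^{-i}))$ satisfy $x_i\le C2^ix_{i+1}^\vartheta$. The sequence $(x_i)$ is bounded and $\vartheta<1$. Iterating gives $x_0\le\prod_{i\ge0}(C2^i)^{\vartheta^i}<\infty$.
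\end{proof}

\section{Approach to equilibrium and eventual regularity}\label{sec:eq}

It remains to find an interval on which Corollary \ref{cor:L1} applies. The next two lemmas adapt the arguments of \cite{AV} and of \cite{Des,Lions}.

\subsection{Compactness}

\begin{lemma}\label{lem:comp}
Let $F_i$ be solutions on $[0,t_*]$, $t_*\ge2$, with $H(F_i(0))\le H_0$. Suppose that they are all in Case I with the same $M_k$, or all in Case II with indices $j_i\to\infty$. Then a subsequence converges in $L^1(\ang v^{2+\nu}dt\,dx\,dv)$ to a function $F$ which satisfies \eqref{ren}. If $F_i(0)\to F_0$ in $L^1$, then \eqref{ren} holds with initial value $\beta(F_0)$.
\end{lemma}

\begin{proof}
By the entropy bound, the functions $F_i$ and their densities are uniformly integrable. By \eqref{hyp} or \eqref{mom}, a time-integrated moment of order larger than $2+\nu$ is bounded.

Each $F_i$ satisfies \eqref{ren} with equality, with its own kernel and with the factor $\alpha$ in the collision terms. By \eqref{cancel} and \eqref{dual}, the terms in the first two lines of the right side are bounded in $L^1_{t,x}(H^{-r}_{v,\rm loc})$ for some $r$. The terms in the last line are nonnegative, so testing the equation shows that they are bounded in $L^1_{\rm loc}$. For a bounded sequence whose transport derivatives are bounded in this way, the averaging lemma \cite{DLM,PS} says that averages against functions in $C_c^\infty(\R^n_v)$ are compact in $L^1_{\rm loc}$. This applies to $\beta(F_i)$, and by uniform integrability the averages of $F_i$ are compact too.

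To get strong compactness we show that translations in $v$ act equicontinuously on $(F_i)$ in $L^1_{t,x,v}$. In Case II the bound on $\int\mathcal P\,dt$ bounds $\nabla_vF_i$ in $L^1$. In Case I we use the main estimate of \cite{ADVW}, applied to a smaller kernel with a smooth bounded kinetic factor. It bounds $\sqrt g$ in $H^s_{\rm loc}(\R^n)$ in terms of a lower bound on $\int g\,dv$ and an upper bound on
\[
\Lambda(g)=D(g)+\int g(\ang v^2+\log_+g)\,dv .
\]
Hence each set $\{g\ge0:\Lambda(g)\le K\}$ is relatively compact in $L^1(\R^n)$. The set of $(t,x)$ where $\Lambda(F_i)>K$ has measure $O(1/K)$, so it carries uniformly little mass. Equicontinuity follows.

Thus a subsequence converges almost everywhere and in the stated norm. In particular $\alpha\to1$ almost everywhere. The first two lines of \eqref{ren} pass to the limit by \eqref{cancel}, \eqref{dual} and dominated convergence. For the last line we use Fatou's lemma and the weak lower semicontinuity of the $L^2$ norm.
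\end{proof}

\begin{lemma}\label{lem:rigid}
For all $H_0$ and $\eta>0$ there are $\eta'>0$ and $j_0$ with the following property. Suppose that $H(F(t_0))\le H_0$ and $\int_{t_0}^{t_0+2}\mathcal P\,dt\le\eta'$, and in Case II that $j\ge j_0$. Then $\int_{t_0}^{t_0+2}\!\int|F-\mu|\le\eta$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem:comp} gives a limit $F\ne\mu$ of solutions on $[0,2]$ whose entropy production tends to zero. In Case I, Fatou's lemma shows that $F(t,x,\cdot)$ is a Maxwellian or zero for a.e.\ $(t,x)$. In Case II, the logarithmic Sobolev inequality shows that it is a multiple of $\mu$.

In either case $F$ is smooth in $v$, and the right side of \eqref{ren} equals $\beta'(F)(\Q(F,F)+\kappa\LL F)=0$. Letting $\beta$ increase to the identity gives $\TT F\ge0$. The mass is constant, so $\TT F=0$.

Therefore $F(t+d,x,v)=F(t,x-dv,v)$ almost everywhere. For a.e.\ $t$, $d$, $x$ and $\tilde x$, the functions $F(t+d,x,\cdot)$ and $F(t,\tilde x,\cdot)$ then agree on the lattice $(x-\tilde x+\mathbb Z^n)/d$. Each of them is zero or the exponential of a quadratic polynomial, so they coincide. Thus $F$ is a Maxwellian independent of $(t,x)$. By \eqref{norm} in Case I, and by the unit mass in Case II, $F=\mu$. This is a contradiction.
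\end{proof}

\subsection{Eventual boundedness}

\begin{proposition}\label{event}
Let $H(F(0))\le H_0$ and $\eta>0$. There are $T_1$ and $j_0$, depending also on $H_0$ and $\eta$, such that
\[
F(t)\le(\lambda_0+1)w\qquad\text{and}\qquad H(F(t))\lesssim\sqrt\eta
\]
for all $t\ge T_1$ in the interval of existence. In Case II we require $j\ge j_0$.
\end{proposition}

\begin{proof}
We may assume that $\eta$ is small, and in particular that $\eta\le\eta_0$. Take $\eta'$ and $j_0$ from Lemma \ref{lem:rigid}, and let $T_1=2H_0/\eta'+4$. Since $\int\mathcal P\,dt\le H_0$, some interval $[t_0,t_0+2]\subset[0,T_1-2]$ has entropy production at most $\eta'$. By Lemma \ref{lem:rigid} and Corollary \ref{cor:L1}, there is a time in $[t_0+1,t_0+2]$ at which $F\le(\lambda_0+1)w$ and $\int|F-\mu|\le\eta$. At that time, because $q>n+4$,
\[
H(F)\le\int|F-\mu|\Big(1+\log_+\frac F\mu\Big)\lesssim\int|F-\mu|\ang v^2\lesssim\sqrt\eta .
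\]
This bound persists at all later times. By the Csisz\'ar--Kullback--Pinsker inequality, $\int|F-\mu|\le\eta_0/2$ for all $t\ge T_1-2$, if $\eta$ is small. We apply Corollary \ref{cor:L1} on $[t-2,t]$ for each $t\ge T_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Proposition \ref{event} gives \eqref{bound}. Since $\eta$ is arbitrary, it also gives the function $\varpi$. If $H_0$ is small, Corollary \ref{cor:L1} applies directly on every interval of length $2$.

Suppose now that \eqref{hyp} holds for every $k$. Let $T_1$ be the time given by Proposition \ref{event} for $q_0=n+\nu+5$ and $\eta=1$. Corollary \ref{cor:q} gives \eqref{bound} for every $q$, with $T_*=T_1+2$.

For $t\ge T_*$ the mass, energy and entropy densities are then bounded above, and by assumption the mass density is bounded below. For $0\le\gamma+2s\le2$, the main theorem of \cite{IS} states that these bounds, together with rapid pointwise decay at the initial time, bound every $\ang v^q\partial_{t,x,v}^rF$ uniformly at positive times. We apply it starting from $T_*$. Under the same hypotheses \cite{IMS2} gives a uniform Gaussian lower bound. Uniform smoothness, decay and such a lower bound are the hypotheses of \cite{DV}, which gives the rate $O(t^{-\infty})$. \qed

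\subsection{Proof of Theorem \ref{thm2}}
Choose smooth, rapidly decaying data $F_{0,j}\ge0$ of unit mass, with $F_{0,j}\to F_0$ in $L^1$ and $H(F_{0,j})\to H(F_0)$. Let $F_j$ be the corresponding solutions in Case II. By Lemma \ref{lem:comp} and Fatou's lemma, a subsequence converges on every bounded time interval to a renormalized solution $F$ with defect measure.

By Corollary \ref{cor:univ}, $H(F_j(1))\le C$. From now on no constant depends on $F_0$. Proposition \ref{event}, applied from time $1$ with $q_0=n+a+\nu+5$, gives a time $T_1$ such that $F_j\le C\ang v^{-q_0}$ for $t\ge T_1$ and all large $j$.

Next we bound the moments $m_i(t)=\int F_j\ang v^i$ for $i\ge2$. A second-order Taylor expansion gives
\[
\Big|\int B_j\big(\ang{v'}^i+\ang{v_*'}^i-\ang v^i-\ang{v_*}^i\big)\,d\sigma\Big|\le C_i|v-v_*|^{\gamma+2}\big(\ang v+\ang{v_*}\big)^{i-2}.
\]
For $t\ge T_1$ we use the pointwise bound on one of the two factors $F_j$. Since $a>\nu$,
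\[
m_i'\le C_im_{i+\nu}-\kappa\,m_{i+a}\le C_i'-\tfrac\kappa2\,m_i^{1+a/i}.
\]
So every moment is bounded for $t\ge T_1+1$. By Corollary \ref{cor:q}, $F_j\le C_q\ang v^{-q}$ for all $q$ and all $t\ge T_1+2$. In particular $\alpha=1$ at these times when $j$ is large.

Lemma \ref{lem:smooth} now bounds all derivatives of $F_j$, with all weights, for $t\ge T_*=T_1+3$. These bounds pass to $F$, and they allow us to pass to the limit pointwise in the equation. Proposition \ref{event} shows that $H(F(t))\to0$ uniformly in $F_0$. Interpolation gives convergence in every weighted Sobolev norm. \qed

\appendix

\section{Carleman's representation and the cancellation lemma}\label{app:A}

The facts in this appendix are standard; see \cite{ADVW,AV,Sil} and \cite[Appendix A]{GS}. The upper bounds hold uniformly for $B$ and for the truncated kernels. For $B$ itself, angular integrals are principal values.

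Let $z=v-v_*$, $y=v'-v$ and $\omega=v_*'-v$. Then $y\perp\omega$, $v_*=v+y+\omega$ and $|y|=|z|\sin(\theta/2)$. The condition $\theta\le\pi/2$ means that $|y|\le|\omega|$. By \eqref{ker2} and the symmetry about the axis $z$,
\begin{equation}\label{ang}
\int B\ind_{|y|>1}d\sigma\lesssim|z|^{\gamma+2s},\quad \Big|\int By\,d\sigma\Big|\lesssim|z|^{\gamma+1},\quad \int B|y|^2d\sigma\lesssim|z|^{\gamma+2}.
\end{equation}

For fixed $v$, Carleman's change of variables reads
\begin{equation}\label{carl}
B\,dv_*\,d\sigma=\mathsf b(\omega,y)\,d\pi_y\,d\omega=\frac{|\omega|}{|y|}\,\mathsf b(\omega,y)\,d\pi_\omega\,dy,\qquad \mathsf b=\frac{2^{n-1}B}{|\omega|\,|z|^{n-2}} .
\end{equation}
Here $d\pi_y$ and $d\pi_\omega$ are Lebesgue measure on $\omega^\perp$ and on $y^\perp$. The function $\mathsf b$ depends only on $|\omega|$ and $|y|$, and
\[
\mathsf b\lesssim|\omega|^{\gamma+2s}|y|^{1-n-2s}\ind_{|y|\le|\omega|}.
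\]
For the untruncated kernel the reverse inequality holds as well.

The cancellation lemma \cite[Lemma 1]{ADVW} states that
\begin{equation}\label{cancel}
\int dv_*\,d\sigma\ B\,(f_*'-f_*)=(S*f)(v),
\end{equation}
where $S$ is radial and $|S(z)|\lesssim|z|^\gamma$. Consequently
\begin{equation}\label{Qcarl}
\Q(f,g)=(S*f)\,g+\int d\omega\ f(v+\omega)\int_{y\perp\omega}d\pi_y\ \mathsf b(\omega,y)\big(g(v+y)-g(v)\big).
\end{equation}

Finally, for $\varphi\in C^2$ supported in $|v|\le r$,
\begin{equation}\label{dual}
\begin{gathered}
\int\Q(f,g)\varphi\,dv=\int dv\,dv_*\ f_*\,g\int d\sigma\,B(\varphi'-\varphi),\\
\Big|\int d\sigma\,B(\varphi'-\varphi)\Big|\le\|\varphi\|_{C^2}\,\mathcal J_r(v,v_*),\qquad \int\mathcal J_r\,dv\le C_r\ang{v_*}^\nu .
\end{gathered}
\end{equation}
Indeed, splitting at $|y|=1$, one can take
\[
\mathcal J_r=C(|z|^\gamma+|z|^{\gamma+2s})\ind_{|v|\le r+1}+\int d\sigma\,B\,\ind_{|y|>1}\ind_{|v'|\le r}.
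\]
The last term is integrated using \eqref{carl}, with the roles of $v$ and $v_*$ exchanged.

\section{Smoothness of bounded solutions}\label{app:B}

\begin{lemma}\label{lem:smooth}
In Case II, suppose that on $[t_0,t_0+3]$ we have $\alpha=1$ and $F\le C_q\ang v^{-q}$ for all $q$. Then on $[t_0+1,t_0+2]$ all derivatives of $F$ are bounded with all polynomial weights. The bounds depend on the $C_q$ but not on $j$.
\end{lemma}

\begin{proof}
We give $\partial_v$ order $1$ and $\partial_x$ order $3$. Fix $r=3l+2$ with $l\ge1$, and let $\vartheta=(1-s)/r$ and
\[
X(t)=1+\big\||D_x|^{r/3}F\big\|_{L^2_{x,v}}+\big\||D_v|^rF\big\|_{L^2_{x,v}}.
\]

{\em Lower-order terms.} Let $F=\sum_{i\ge0}F^{(i)}$ be a Littlewood--Paley decomposition with $1+|D_x|^{1/3}+|D_v|\approx2^i$ on the $i$-th piece. Let $\partial$ be a derivative of order $r'$ and let $K\ge0$. The pointwise bounds give $\|\ang v^K\partial F^{(i)}\|_\infty\lesssim2^{ir'}$. Interpolating with $\|\partial F^{(i)}\|_2\lesssim2^{i(r'-r)}X$, we get
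\begin{equation}\label{LP}
\|\ang v^K\partial F^{(i)}\|_2\lesssim2^{i(r'-r+1-s)}X^{1-\vartheta}.
\end{equation}
Hence $\|\ang v^K\partial F\|_2\lesssim X^{1-\vartheta}$ whenever $r'\le r-1$.

{\em The collision term.} In \eqref{Qcarl} we may replace $g(v+y)-g(v)$ by half the symmetric second difference. Since $y\perp\omega$, we have $\ang\omega\lesssim\ang{v+\omega}\ang{v+cy}$ for all $c\in[-1,1]$. Let $\{p,p'\}=\{2,\infty\}$ and let $K$ be large. Minkowski's and H\"older's inequalities then give
\[
\|\Q(f,g)\|_2\lesssim\|\ang v^Kf\|_p\,\|\ang v^Kg\|_{p'}^{1-s}\,\big\|\ang v^K(|g|+|\nabla_v^2g|)\big\|_{p'}^s .
\]
Let $\partial$ have order $r-2$. We expand $\partial\Q(F^{(i)},F^{(i')})$ by the Leibniz rule and put the factor of higher frequency in $L^2$. By \eqref{LP},
\[
\|\partial\Q(F,F)\|_2\lesssim\sum_{i\ge0}(i+1)\,2^{i(-2+2s+1-s)}X^{1-\vartheta}\lesssim X^{1-\vartheta}.
\]

{\em The linear estimate.} From here on, norms are in $L^2_{t,x,v}$. For a constant $c>0$, Bouchut's estimate \cite{Bou} is
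\[
c\|\Delta_vf\|+c^{1/3}\big\||D_x|^{2/3}f\big\|\le C_n\|(\TT-c\Delta_v)f\| .
\]
It holds for each spatial frequency separately, and hence on the torus. Take a partition of unity in $v$ at a small fixed scale. On each piece $\ang v^a$ has small relative oscillation, so we can freeze it. For $f$ compactly supported in time this yields
\[
\|\Delta_vf\|+\big\||D_x|^{2/3}f\big\|\lesssim\|(\TT-\kappa\LL)f\|+\big\|\ang v^{1+a}(|f|+|\nabla_vf|)\big\| .
\]

Let $\xi(t)\in[0,1]$ be a smooth cut-off, supported in $(t_0,t_0+3)$ and equal to $1$ on $[t_0+1,t_0+2]$, with $|\xi'|\lesssim\xi^{1-\vartheta}$. Apply the last estimate to $f=\xi\,\partial_{x_i}^lF$. This bounds $\|\xi|D_x|^{r/3}F\|$ by $C\|(\xi X)^{1-\vartheta}\|_{L^2_t}$.

Then apply it to $f=\xi\,\partial_{v_i}^{3l}F$. The commutator with $\LL$ has order at most $r-1$ and coefficients of polynomial growth. The commutator with $\TT$ is a multiple of $\xi\,\partial_{x_i}\partial_{v_i}^{r-3}F$. By interpolation, its norm is at most a small multiple of $\|\xi|D_v|^rF\|$ plus $C\|\xi|D_x|^{r/3}F\|$. Altogether
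\[
\|\xi X\|_{L^2_t}\lesssim\|(\xi X)^{1-\vartheta}\|_{L^2_t}\lesssim\|\xi X\|_{L^2_t}^{1-\vartheta}.
\]
The left side is finite, so it is bounded by a constant. Since $l$ is arbitrary, \eqref{LP} bounds all derivatives in $(x,v)$, with all weights, in $L^{2/(1-\vartheta)}_tL^2_{x,v}$. In particular, by the equation and the bound on the collision term, their first time derivatives are bounded in $L^1_tL^2_{x,v}$. So the bounds hold uniformly in time. The equation then bounds the higher time derivatives.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani, B. Wennberg, {\em Entropy dissipation and long-range interactions}, Arch. Ration. Mech. Anal. 152 (2000).

\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu, T. Yang, {\em The Boltzmann equation without angular cutoff in the whole space: I, Global existence for soft potential}, J. Funct. Anal. 262 (2012).

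\bibitem{AV} R. Alexandre, C. Villani, {\em On the Boltzmann equation for long-range interactions}, Comm. Pure Appl. Math. 55 (2002).

\bibitem{AMSY} R. Alonso, Y. Morimoto, W. Sun, T. Yang, {\em De Giorgi argument for weighted $L^2\cap L^\infty$ solutions to the non-cutoff Boltzmann equation}, J. Stat. Phys. 190 (2023).

\bibitem{Bed} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, {\em Finite time singularities in the Landau equation with very hard potentials}, arXiv:2602.05981.

\bibitem{Bou} F. Bouchut, {\em Hypoelliptic regularity in kinetic equations}, J. Math. Pures Appl. 81 (2002).

\bibitem{Des} L. Desvillettes, {\em Convergence to equilibrium in large time for Boltzmann and B.G.K. equations}, Arch. Ration. Mech. Anal. 110 (1990).

\bibitem{DV} L. Desvillettes, C. Villani, {\em On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation}, Invent. Math. 159 (2005).

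\bibitem{DL88} R. J. DiPerna, P.-L. Lions, {\em On the Fokker--Planck--Boltzmann equation}, Comm. Math. Phys. 120 (1988).

\bibitem{DL89} R. J. DiPerna, P.-L. Lions, {\em On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989).

\bibitem{DLM} R. J. DiPerna, P.-L. Lions, Y. Meyer, {\em $L^p$ regularity of velocity averages}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991).

\bibitem{FRW} X. Fern\'andez-Real, X. Ros-Oton, M. Weidner, {\em Regularity for the Boltzmann equation conditional to pressure and moment bounds}, Comm. Math. Phys. 406 (2025).

\bibitem{GH} W. Golding, C. Henderson, {\em Global smooth solutions to the inhomogeneous Landau--Fermi--Dirac equation}, arXiv:2608.31071.

\bibitem{GHS} W. Golding, C. Henderson, L. Silvestre, {\em Pointwise bounds and obstructions to blowup for the Landau and Boltzmann equations}, arXiv:2605.20426.

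\bibitem{GGIV} F. Golse, M. P. Gualdani, C. Imbert, A. Vasseur, {\em Partial regularity in time for the space-homogeneous Landau equation with Coulomb potential}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{GIS} F. Golse, C. Imbert, L. Silvestre, {\em Partial regularity in time for the space-homogeneous Boltzmann equation with very soft potentials}, preprint (2023).

\bibitem{GS} P. T. Gressman, R. M. Strain, {\em Global classical solutions of the Boltzmann equation without angular cut-off}, J. Amer. Math. Soc. 24 (2011).

\bibitem{HJKLP} L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, {\em A kinetic concentration criterion for large-data Boltzmann dynamics}, arXiv:2610.12093.

\bibitem{HST} C. Henderson, S. Snelson, A. Tarfulea, {\em Classical solutions of the Boltzmann equation with irregular initial data}, arXiv:2207.03497.

\bibitem{IMS1} C. Imbert, C. Mouhot, L. Silvestre, {\em Decay estimates for large velocities in the Boltzmann equation without cutoff}, J. \'Ec. polytech. Math. 7 (2020).

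\bibitem{IMS2} C. Imbert, C. Mouhot, L. Silvestre, {\em Gaussian lower bounds for the Boltzmann equation without cutoff}, SIAM J. Math. Anal. 52 (2020).

\bibitem{IS} C. Imbert, L. Silvestre, {\em Global regularity estimates for the Boltzmann equation without cut-off}, J. Amer. Math. Soc. 35 (2022).

\bibitem{ISV} C. Imbert, L. Silvestre, C. Villani, {\em On the monotonicity of the Fisher information for the Boltzmann equation}, preprint (2024).

\bibitem{JSWZZ} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, {\em On blow-up for the cut-off Boltzmann equation with very hard potentials}, arXiv:2611.02970.

\bibitem{Lee} D. Lee, {\em Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations}, arXiv:2611.23902.

\bibitem{Leray} J. Leray, {\em Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934).

\bibitem{Lions} P.-L. Lions, {\em Compactness in Boltzmann's equation via Fourier integral operators and applications I}, J. Math. Kyoto Univ. 34 (1994).

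\bibitem{OS} Z. Ouyang, L. Silvestre, {\em Conditional $L^\infty$ estimates for the non-cutoff Boltzmann equation in a bounded domain}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{PT} P. B. Parks, R. J. Turnbull, {\em Effect of transonic flow in the ablation cloud on the lifetime of a solid hydrogen pellet in a plasma}, Phys. Fluids 21 (1978).

\bibitem{PS} B. Perthame, P. E. Souganidis, {\em A limiting case for velocity averaging}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998).

\bibitem{Serre} D. Serre, {\em Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

\bibitem{SS} D. Serre, L. Silvestre, {\em Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates}, Arch. Ration. Mech. Anal. 234 (2019).

\bibitem{Sil} L. Silvestre, {\em A new regularization mechanism for the Boltzmann equation without cut-off}, Comm. Math. Phys. 348 (2016).

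\bibitem{Zhu} Y. Zhu, {\em Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one}, arXiv:2612.02164.

\end{thebibliography}

\end{document}
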